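# Tensor tomography and lens rigidity for non-trapping surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a unique continuation theorem for the geodesic transport equation on an arbitrary smooth Riemannian surface. It implies that, near a strictly convex boundary point, integrals over short geodesics determine a symmetric tensor field up to a potential field, and boundary distances determine the metric. Consequently, on every compact non-trapping surface with strictly convex boundary, the ray transform is injective modulo potential fields for tensors of every order, and the lens data determine the surface up to isometry. Conjugate points are allowed and no analyticity is assumed. This proves the two-dimensional case of a conjecture of Paternain, Salo and Uhlmann.

## 1. Introduction

Agrawal, Krishnan and Sahoo [AKS], following Ilmavirta and Mönkkönen [IM], proved unique continuation and partial data theorems for Euclidean ray transforms of tensor fields. The motivating applications, such as travel time tomography, take place in curved geometry. There the basic questions are the following.

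1. Do the short geodesics near a strictly convex boundary point determine the unknown near that point?
2. Is the ray transform injective, modulo potential fields, on every compact non-trapping manifold with strictly convex boundary? This was conjectured in [PSU].
3. Is such a manifold determined by its lens data?

We answer all three affirmatively in dimension two.

### Previous results

A compact manifold is *simple* if it is non-trapping, has strictly convex boundary and has no conjugate points.

* **Simple surfaces, full data.** Injectivity is due to Mukhometov [Mu] for functions and to Paternain, Salo and Uhlmann [PSU] for tensors of all orders. Attenuations are treated in [SaU, PS]. Boundary rigidity is due to Pestov and Uhlmann [PU]. Convexity is relaxed in [GMT], still without conjugate points.
* **Dimension at least three.** The local problems were solved by Uhlmann and Vasy [UV], by Stefanov, Uhlmann and Vasy [SUV1, SUV2], and with matrix weights in [PSUZ]. Global results follow when a strictly convex function exists. The method fails in dimension two.
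* **Real-analytic metrics.** Local injectivity and support theorems are in [SU1, KS], and lens rigidity results are in [Va]. Mazzucchelli, Salo and Tzou [MST] answered Question 2 for functions on analytic surfaces.

To my knowledge, all three questions were open for smooth surfaces. Two obstacles are specific to dimension two. Local injectivity is false for general smooth positive weights [Bo], and conjugate points destroy stability [MSU].

### Results

All objects are $C^\infty$. Let $\pi:SM\to M$ be the unit circle bundle, $X$ the geodesic vector field and $\phi_t$ its flow. A *chord* is a geodesic with both endpoints on $\partial M$.

A function on $SM$ has a Fourier series on each fibre. It has *degree* $\le m$ if the modes with $|k|>m$ vanish. Degree $\le-1$ means that the function is zero. Symmetric $m$-tensor fields are the functions of degree $\le m$ with the parity of $m$, and the symmetrized derivative $\mathrm d$ corresponds to $X$.

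An *attenuation* is an $N\times N$ matrix function $\mathbb A$ on $SM$ of degree $\le1$. For a chord $\gamma:[0,T]\to M$ put $I_{\mathbb A}f(\gamma)=u(T)$, where $\dot u+\mathbb Au=f$ along $\gamma$ and $u(0)=0$. For $\mathbb A=0$ this is the usual ray transform $If$.

We call a function $f$ of degree $\le m$ *potential in an open set* $O\subset M$ if $f=(X+\mathbb A)u$ on $SO$ for a smooth $u$ of degree $\le m-1$ that vanishes over $O\cap\partial M$. For $m=0$ this means $f=0$ in $O$. For an $m$-tensor field and $\mathbb A=0$ it means $f=\mathrm dv$ in $O$ with $v=0$ on $O\cap\partial M$.

**Theorem 1 (ray transforms).** *Let $(M,g)$ be a compact connected surface with boundary, let $\mathbb A$ be an attenuation, and let $f\in C^\infty(SM;\mathbb C^N)$ have degree $\le m$.*

*(a) Suppose $\partial M$ is strictly convex at $p$ and $I_{\mathbb A}f=0$ on all chords contained in some neighbourhood of $p$. Then $f$ is potential near $p$.*

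*(b) Suppose $\partial M$ is strictly convex. Let $O\subset M$ be open and carry a strictly convex function $\varphi$ such that $\{\varphi\ge c\}$ is compact for each $c\in\varphi(O)$. If $I_{\mathbb A}f=0$ on all chords contained in $O$, then $f$ is potential in $O$.*

*(c) If $M$ is non-trapping with strictly convex boundary and $I_{\mathbb A}f=0$, then $f$ is potential in $M$.*

The *lens data* assign to each inward unit vector at the boundary the exit time and exit vector of its geodesic. Boundary vectors of two surfaces are identified by their tangential and normal components.

**Theorem 2 (rigidity).** *Let $(M,g)$ and $(\tilde M,\tilde g)$ be compact connected surfaces with the same boundary.*

*(a) Suppose both boundaries are strictly convex at $p$ and the boundary distance functions agree near $(p,p)$. Then there is an isometry between neighbourhoods of $p$ that fixes the boundary pointwise.*

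*(b) Suppose both boundaries are strictly convex, $M$ is non-trapping, and the boundary metrics and lens data agree. Then there is an isometry $M\to\tilde M$ that fixes the boundary pointwise.*

The next result is a curved version of [AKS, Corollary 2.3] for sets $U$ that reach the boundary. We do not treat sets $U$ lying in the interior.

**Theorem 3 (geodesics through a small set).** *Let $(M,g)$ be a simple surface and $U\subset M$ an open set meeting $\partial M$. Let $f$ be a symmetric $m$-tensor field supported in the interior. If $If=0$ on all chords meeting $U$, then $f$ is potential in $M$.*

All three theorems follow from one unique continuation principle. On an oriented surface, write $u\in\mathcal H_k$ *over* a set if all Fourier modes of $u$ of index less than $k$ vanish there. Call a real function $\rho$ *convex at* $p$ if
$$\rho(p)=0,\qquad d\rho(p)\ne0,\qquad \nabla^2\rho(v,v)>0\quad\text{for }0\ne v\in\ker d\rho(p).$$

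**Theorem 4 (unique continuation).** *Let $V$ be an oriented Riemannian surface without boundary, let $\rho$ be convex at $p\in V$, and let $k\in\mathbb Z$. Suppose $u\in C^\infty(SV)$ satisfies $Xu\in\mathcal H_{k-1}$ over $V$ and $u\in\mathcal H_k$ over $\{\rho>0\}$. Then $u\in\mathcal H_k$ over a neighbourhood of $p$.*

### Method and sources

Theorem 4 reduces to a statement about a first integral $h$ of the geodesic flow. We first continue $h$ to complex directions near the two directions tangent to $\{\rho=0\}$. A conservation law then gives moment identities for $h$. The continuation lets us move the contour in these identities away from the tangent directions, and on the new contour the moments form a complete system.

Fibrewise holomorphic first integrals come from [PU, SaU]. Their interpretation as holomorphic functions on a twistor space is due to Bohr and Paternain [BP], and the pair $(\nu,\zeta)$ below is a version of the local blow-down map of [BMP1]. The continuation step is an edge-of-the-wedge theorem in the spirit of [AH], proved with the Baouendi–Treves approximation [BT]. The moment argument is modelled on Strichartz's proof of the support theorem [St], and Lemma 7 is in the spirit of Wermer [We]. The rigidity of holomorphic discs in Section 6 is related to [LM, BMP2].

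Apart from textbook facts, the proofs use three published results.

* **(E1)** [BGL], [PSUZ, Lemma 2.2]. A compact connected non-trapping surface with strictly convex boundary carries a smooth strictly convex function.
* **(E2)** [LSU, SU2]. Near a strictly convex boundary point, the lens data of short chords determine the full jet of the metric at the boundary, in boundary normal coordinates.
* **(E3)** [BP]. On a simple surface, each attenuation $\mathbb A$ admits a smooth invertible matrix function $R$ with $(X+\mathbb A)R=0$ and $R,R^{-1}\in\mathcal H_0$. This is needed only when $\mathbb A\ne0$.

## 2. Holomorphic first integrals

Use an isothermal coordinate $z=x+iy$, so that $g=e^{2\lambda}|dz|^2$. Let $\theta$ be the angle of a unit vector with $\partial_x$, and put $\mu=e^{i\theta}$. Then
$$e^\lambda X=\cos\theta\,\partial_x+\sin\theta\,\partial_y+(\lambda_y\cos\theta-\lambda_x\sin\theta)\,\partial_\theta. \tag{1}$$
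For $u=\sum u_k(z)\mu^k$ this reads
$$e^\lambda(Xu)_k=(\partial_z-(k-1)\lambda_z)u_{k-1}+(\partial_{\bar z}+(k+1)\lambda_{\bar z})u_{k+1}. \tag{2}$$

A *first integral* is a smooth solution of $Xw=0$. We call it *holomorphic* if $w\in\mathcal H_0$. In that case $w$ extends smoothly to $|\mu|\le1$, holomorphically in $\mu$. The extension is annihilated by (1) for $\operatorname{Im}\theta\ge0$, because $\mu Xw$ is holomorphic in $\mu$ and vanishes on the circle. By (2), a holomorphic first integral satisfies
$$\partial_{\bar z}w_0=0,\qquad\partial_{\bar z}(e^\lambda w_1)=0. \tag{3}$$

Given $p$, a quadratic holomorphic change of coordinate arranges $z(p)=0$, $\lambda(0)=0$ and $d\lambda(0)=0$. To *rescale by* $\varepsilon$ means to dilate the coordinate and multiply the metric by $\varepsilon^{-2}$, which gives
$$g_\varepsilon=e^{2\lambda(\varepsilon z)}|dz|^2.$$
Rescaling does not change angles or first integrals. The family $g_\varepsilon$ is smooth up to $\varepsilon=0$, where it is Euclidean. For small $\varepsilon$ it is simple on $\{|z|\le4\}$. Put $B=\{|z|\le2\}$.

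**Lemma 5.** *For small $\varepsilon$ and every smooth $f\in\mathcal H_{-1}$ on $B\times S^1$, there is a smooth $U\in\mathcal H_0$ on $B\times S^1$ with $X_\varepsilon U=f$ and $\|U\|_{C^1}\le C\|f\|_{C^5}$. The constant $C$ is independent of $\varepsilon$.*

*Proof.* Fix $k\in\{-1,-2\}$ and $a\in C^\infty(B)$. We first construct a first integral $w$ on $B\times S^1$, with the parity of $k$, such that
$$w_k=a,\qquad\|w\|_{C^2}\le C\|a\|_{C^5}. \tag{4}$$

Choose a real $\chi\in C_c^\infty(\{|z|<3\})$ equal to $1$ near $B$. For a smooth function $b(z)$, let $w$ be the integral of $\chi b\mu^k$ over the whole orbit in $\{|z|\le4\}$ through a given vector. This is a first integral with the parity of $k$. Polar coordinates in the tangent plane give
$$w_k(z)=N_\varepsilon(\chi b)(z):=\frac1\pi\int(\chi b)(\exp_zv)\,e^{ik\vartheta(z,v)}\,\frac{dv}{|v|}.$$
Here $\vartheta(z,v)$ is the change of $\theta$ along $\exp_z(tv)$, $0\le t\le1$. By (1) it is the integral of a smooth one-form, so it is smooth in $(\varepsilon,z,v)$.

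Thus $N_\varepsilon$ has a kernel of the form
$$\alpha_\varepsilon(z,z')\,\big\langle G_\varepsilon(z,z')(z-z'),\,z-z'\big\rangle^{-1/2},$$
where $\alpha_\varepsilon$ and the positive definite matrix $G_\varepsilon$ are smooth in $(\varepsilon,z,z')$, with $\alpha_0=1/\pi$ and $G_0=\mathrm{Id}$. So $N_\varepsilon$ is a pseudodifferential operator of order $-1$ with positive principal symbol. Its amplitude depends smoothly on $\varepsilon$, and $N_0=2(-\Delta)^{-1/2}$.

Place $\{|z|\le4\}$ in a large flat torus and put
$$\mathcal N_\varepsilon=\chi N_\varepsilon\chi+(1-\chi)(1-\Delta)^{-1/2}(1-\chi).$$
These operators are elliptic and depend continuously on $\varepsilon$ in the operator norm $H^4\to H^5$. The operator $\mathcal N_0$ is self-adjoint. It is injective, since $\langle\mathcal N_0b,b\rangle=0$ forces $\chi b=(1-\chi)b=0$. Hence $\mathcal N_\varepsilon:H^4\to H^5$ is invertible for small $\varepsilon$, with uniformly bounded inverse.

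Extend $a$ to the torus and take $b=\mathcal N_\varepsilon^{-1}a$. This is smooth by ellipticity, and $w_k=a$ on $B$. The embedding $H^4\subset C^2$ gives (4).

Now extend $f$ with support in $\{|z|<3\}$ and integrate along the flow. This gives $u$ with $X_\varepsilon u=f$ and $\|u\|_{C^5}\le C\|f\|_{C^5}$ over $B$. Subtracting one odd and one even first integral from (4), we arrange $u_{-1}=u_{-2}=0$ and $\|u\|_{C^2}\le C\|f\|_{C^5}$.

Put $U=\sum_{k\ge0}u_k\mu^k$. Then $X_\varepsilon U$ has only modes $\ge-1$, while $X_\varepsilon(u-U)$ has only modes $\le-2$. Their sum is $f\in\mathcal H_{-1}$, so $X_\varepsilon U=f$. Finally, $u\mapsto U$ is bounded from $C^2$ to $C^1$. ∎

**Corollary 6.** *For small $\varepsilon$, the metric $g_\varepsilon$ has holomorphic first integrals $\nu$ and $\zeta$ over $B$, respectively odd and even in $\mu$, such that as $\varepsilon\to0$*
$$\nu\to\mu,\qquad\zeta\to z-\mu^2\bar z\qquad\text{in }C^1(B\times\{|\mu|\le1\}).$$
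*Moreover $\nu/\mu\to1$ uniformly there. In particular $\nu^k\in\mathcal H_k$ for all $k\in\mathbb Z$.*

*Proof.* The two limits are Euclidean first integrals. Their images under $X_\varepsilon$ lie in $\mathcal H_{-1}$ and tend to zero in $C^\infty$. Correct them by Lemma 5 and take the odd and even parts, respectively. The maximum principle in $\mu$ carries the estimates from the circle to the disc. ∎

## 3. An approximation lemma

**Lemma 7.** *Let $D$ be a compact convex set with $\{|\mu|\le\frac12\}\subset D\subset\{|\mu|\le1\}$, and let $K=[-1,1]\times D\subset\mathbb C^2$. Let $b\in C^1(K;\mathbb C^2)$ be holomorphic in $\mu$ in the interior of $D$, with*
$$|b|,\ |\partial_xb|,\ |\partial_\mu b|\le\delta:=1/30.$$
*Then the closed unital subalgebra $\mathcal P\subset C(K)$ generated by the two components of $\mathrm{id}+b$ contains $x$ and $\mu$.*

*Proof.* Extend $b$ to real $x$ by its values at $x=\pm1$. For $0<\tau\le1$ set
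$$b_\tau(x,\mu)=\frac1{\tau\sqrt\pi}\int_{\mathbb R}e^{-(x-x')^2/\tau^2}\,b\Big(x',\frac{\mu}{1+4\tau}\Big)\,dx'.$$
Let $K_\tau$ be the closed $\tau$-neighbourhood of $K$ in $\mathbb C^2$. The set $(1+4\tau)D=D+4\tau D$ contains the $2\tau$-neighbourhood of $D$. So $b_\tau$ is holomorphic near the compact convex set $K_\tau$, and is therefore a uniform limit of polynomials there.

On $K$ we have $|b_\tau-b|\le5\delta\tau$. For $|\operatorname{Im}x|\le\tau$ the Gaussian kernel has $L^1$ norm at most $e$. Letting derivatives fall on $b$ gives $\|db_\tau\|\le6\delta$ on $K_\tau$.

Suppose $\Psi\in\mathcal P^2$ satisfies $|\Psi-\mathrm{id}|\le\tau$ on $K$. Then $b_\tau\circ\Psi\in\mathcal P^2$. Hence
$$\Psi^{\rm new}=(\mathrm{id}+b)-b_\tau\circ\Psi$$
belongs to $\mathcal P^2$, and
$$|\Psi^{\rm new}-\mathrm{id}|\le|b-b_\tau|+|b_\tau-b_\tau\circ\Psi|\le11\delta\tau\le\tau/2.$$
Start with $\Psi=\mathrm{id}+b$ and $\tau=1$, and iterate. This shows $\mathrm{id}\in\mathcal P^2$. ∎

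## 4. Proof of Theorem 4

Choose coordinates as in Section 2, rotated so that $d\rho(0)$ is a negative multiple of $dy$. The Christoffel symbols vanish at $0$, so near $0$
$$\{\rho\le0\}\subset\{y\ge c_0x^2\}\qquad\text{for some }c_0\in(0,1). \tag{5}$$
This persists under rescaling, with a different $c_0$.

Rescale so that $B\subset V$ and Section 2 applies. Since $X(\nu^{-k}u)\in\mathcal H_{-1}$, Lemma 5 gives $U\in\mathcal H_0$ such that $h=\nu^{-k}u-U$ satisfies
$$Xh=0,\qquad h\in\mathcal H_0\text{ over }\{\rho>0\}.$$
It suffices to prove that $h\in\mathcal H_0$ near $0$.

### Step 1. Continuation near the tangent directions

For $0<\kappa<\frac12$, let $C_\kappa=\{|\mu|\le1,\ |\operatorname{Re}\mu|\ge1-\kappa\}$. This is a union of two small caps of the disc.

**Claim.** *There are $\kappa$ and a neighbourhood $V'$ of $0$ such that $h$ extends from $V'\times(C_\kappa\cap S^1)$ to a continuous function on $V'\times C_\kappa$, holomorphic in $\mu$ in the interior of $C_\kappa$.*

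We treat each cap separately. Fix $\theta_*\in\{0,\pi\}$.

**Coordinates.** The orbit through $(0,\theta_*)$ is locally a graph $y=y_0(x)$, $\theta=\theta_0(x)$. Write
$$y=y_0(x)+a,\qquad\theta=\theta_0(x)+t+is,\qquad q=(t,a),\qquad r^2=|q|^2+s^2,$$
and use $(x,q,s)$, with $s\ge0$, as coordinates.

For the Euclidean pair $(\mu,z-\mu^2\bar z)$, the Jacobian in $q$ at the origin is $\operatorname{diag}(\pm i,2i)$. We may therefore assume that the Jacobian of $(\nu,\zeta)$ is invertible there. Compose $(\nu,\zeta)$ with a complex affine map to obtain a pair $\beta=(\beta',\beta'')$ of holomorphic first integrals with $\beta=0$ and $\partial_q\beta=\mathrm{Id}$ at the origin.

Let $\Pi_x$ be the map in $q$ obtained by following real orbits from the section at $x$ to the section at $0$. Then $\beta(x,q,0)=\beta(0,\Pi_xq,0)$, and the same holds for $h$. The matrix $L(x)=d\Pi_x(0)$ is real, and $L(0)=\mathrm{Id}$. Since $\partial_s\beta=i\partial_t\beta$,
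$$\beta(x,q,s)=L(x)\binom{t+is}{a}+O(r^2). \tag{6}$$

Fix $\ell>0$ so small that $\|L(x)-\mathrm{Id}\|\le\frac12$ for $|x|\le\ell$, and that the central orbit lies over $\{\rho>0\}$ at $x=\pm\ell$. The second condition uses the convexity of $\rho$. For $x=\pm\ell$ and small $r$, the function $h$ is then defined and smooth for $s\ge0$, and holomorphic in $t+is$.

**Approximation at $x=\pm\ell$.** For $w=(w',w'')\in\mathbb C^2$ write $[w]=(w')^2+(w'')^2$. Since $\partial_q\beta=L(x)+O(r)$, there is $r_0>0$ such that
$$\operatorname{Re}\,[\beta(\pm\ell,q,s)-\beta(\pm\ell,\tilde q,s)]\ge\tfrac18|q-\tilde q|^2\qquad\text{for }|q|,|\tilde q|,s\le r_0. \tag{7}$$
Choose a cutoff $\chi(q)$, equal to $1$ near $0$, such that both $\chi_\pm=\chi\circ\Pi_{\pm\ell}$ are supported in $|q|<r_0$. Define entire functions on $\mathbb C^2$ by
$$P_n^{\pm,s}(w)=\frac n\pi\int_{\mathbb R^2}\chi_\pm(q)\,\Big(e^{-n[w-\beta]}\,h\,\det\partial_q\beta\Big)(\pm\ell,q,s)\,dq.$$
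For $s=0$, the substitution $\Pi_{\pm\ell}$ turns both integrals into the same integral over $x=0$. Call this common function $P_n$.

The expression in parentheses is holomorphic in $t+is$. So $\partial_s$ may be replaced by $i\partial_t$ and moved onto $\chi_\pm$ by parts. On the support of $\partial_t\chi_\pm$, (7) and continuity give $\operatorname{Re}[w-\beta]\ge c>0$ when $|w|$ and $s$ are small. For such $w$ and $s$,
$$P_n^{\pm,s}(w)-P_n(w)=O(ne^{-cn}).$$

Next take $w=\beta(\pm\ell,\tilde q,s)$ and substitute $q=\tilde q+\xi/\sqrt n$. By (7) and dominated convergence, uniformly for small $(\tilde q,s)$,
$$P_n^{\pm,s}(w)\longrightarrow h(\pm\ell,\tilde q,s)\,\frac{\det J}{\pi}\int_{\mathbb R^2}e^{-[J\xi]}\,d\xi,\qquad J=\partial_q\beta(\pm\ell,\tilde q,s).$$
The factor multiplying $h$ equals $1$ for real $J$ of positive determinant. By analytic continuation it equals $1$ for all complex $J$ near $L(\pm\ell)$. Thus, for some $r_1>0$,
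$$P_n\circ\beta\to h\quad\text{uniformly on }\{x=\pm\ell,\ s\ge0,\ r\le r_1\}. \tag{8}$$

**A maximum principle.** Put $Q=-i\beta'+\Lambda[\beta]$, where $\Lambda>0$. This is a holomorphic first integral. By (6), for $|x|\le\ell$,
$$\operatorname{Re}Q\ge\tfrac12s-Cr^2+\Lambda\big(\tfrac14|q|^2-3s^2-Cr^3\big),\qquad\partial_\theta Q=-iL_{11}(x)+O(r).$$
Take $\Lambda=4(C+2)$ and then shrink $r_1$. We obtain
$$\operatorname{Re}Q\ge r^2,\qquad\partial_\theta Q\ne0,\qquad\cos\theta\neq0\qquad\text{for }|x|\le\ell,\ s\ge0,\ r\le r_1.$$
Consider the compact set
$$W=\{|x|\le\ell,\ s\ge0,\ r\le r_1,\ \operatorname{Re}Q\le r_1^2/2\}.$$
On $W$ we have $r<r_1$. Since $Q$ is a first integral, a real orbit that meets $W$ stays in $W$ for $-\ell\le x\le\ell$.

We show that for every entire function $P$,
$$\max_W|P\circ\beta|=\max_{W\cap\{x=\pm\ell\}}|P\circ\beta|. \tag{9}$$
Among the maximum points, choose one with the largest $x$. Suppose that $|x|<\ell$ there.

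If $s=0$, the real orbit through this point contains maximum points with larger $x$, which is a contradiction.

If $s>0$, the level set of $Q$ through the point is locally a smooth graph $\theta=\Theta(z)$ contained in $W$. Write (1) as $Y+\sigma\partial_\theta$, with $Y=\cos\theta\,\partial_x+\sin\theta\,\partial_y$. On the graph we have both $YQ+\sigma\,\partial_\theta Q=0$ and $YQ+(Y\Theta)\,\partial_\theta Q=0$. Hence $Y\Theta=\sigma$. It follows that $F(z)=P(\beta(z,\Theta(z)))$ satisfies $(\cos\Theta\,\partial_x+\sin\Theta\,\partial_y)F=0$, that is,
$$\partial_{\bar z}F=-e^{2i\Theta}\,\partial_zF.$$
This is a Beltrami equation with a smooth coefficient of modulus $e^{-2s}<1$. So $F$ is holomorphic in a suitable local coordinate. Its modulus has a local maximum, so it is locally constant. Again there are maximum points with larger $x$. This proves (9).

Apply (9) to $P_n-P_{n'}$. By (8), $P_n\circ\beta$ converges uniformly on $W$. The limit is continuous, and holomorphic in $\theta$ in the interior. On $s=0$ it equals $h$, because both functions are constant on real orbits and they agree at $x=\ell$. Finally, $W$ contains all points with $s\ge0$ and $(z,\theta)$ close to $(0,\theta_*)$. The Claim follows.

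### Step 2. Moments

Now $\kappa$ is fixed. Put
$$D=\{|\mu|\le1,\ |\operatorname{Re}\mu|\le1-\kappa\},\qquad K=[-1,1]\times D.$$
Rescale again, by an amount depending on $\kappa$, so that $B\subset V'$ and (5) holds in $B$. Take a new pair $(\nu,\zeta)$ from Corollary 6.

For $|c|\le1$, restrict this pair to $z=x+ic$ and regard it as a function of $(x,\mu)\in K$. In the Euclidean case $\zeta=x(1-\mu^2)+ic(1+\mu^2)$, and $1-\mu^2$ has no zero on $D$. Define
$$\xi=\frac{\zeta-ic(1+\nu^2)}{1-\nu^2}.$$
By Corollary 6, $(\xi,\nu)\to(x,\mu)$ in $C^1(K)$ as the scale tends to zero, uniformly in $c$. Fix the scale so that Lemma 7 applies to $(\xi,\nu)$ and $|\operatorname{Re}\nu|\le1-\kappa/2$ on $K$. By Runge's theorem, $\xi$ is a uniform limit on $K$ of polynomials in $\nu,\zeta$. Lemma 7 therefore gives
$$\text{each }x^l\mu^j\ (l,j\ge0)\text{ is a uniform limit on }K\text{ of polynomials in }\nu,\zeta. \tag{10}$$

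Let $P$ be a polynomial and put $H=\nu^2h\,P(\nu,\zeta)$. This is a first integral. By (1),
$$\partial_x(e^\lambda H\cos\theta)+\partial_y(e^\lambda H\sin\theta)+\partial_\theta\big(e^\lambda H(\lambda_y\cos\theta-\lambda_x\sin\theta)\big)=0.$$
Hence the plane vector field $\int_0^{2\pi}e^\lambda H\,(\cos\theta,\sin\theta)\,d\theta$ is divergence free. It vanishes on $\{\rho>0\}$, because $H\in\mathcal H_2$ there.

Take $|c|<c_0$ and integrate over the rectangle $[-1,1]\times[-1,c]$. By (5), only the top side contributes to the flux. Since $\sin\theta\,d\theta=(1-\mu^2)\,d\mu/(2\mu^2)$, we obtain on $y=c$
$$\int_{-1}^1\oint_{|\mu|=1}(1-\mu^2)\,G\,P(\nu,\zeta)\,d\mu\,dx=0,\qquad G=e^\lambda(\nu/\mu)^2h. \tag{11}$$

By the Claim and Cauchy's theorem on the two caps, the circle in (11) may be replaced by $\partial D$. By (10), we may then replace $P(\nu,\zeta)$ by $x^l\mu^j$. Move the contour back to the circle and apply the Weierstrass approximation theorem in $x$. This gives
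$$\oint_{|\mu|=1}(1-\mu^2)\,G(x+ic,\mu)\,\mu^j\,d\mu=0\qquad(|x|\le1,\ j\ge0).$$
Thus $G_{-j-1}=G_{-j-3}$ for all $j\ge0$. Fourier coefficients tend to zero, so all negative modes of $G$ vanish. Since $\mu/\nu\in\mathcal H_0$, we conclude that $h\in\mathcal H_0$ over $\{|x|<1,\ |y|<c_0\}$. This proves Theorem 4. ∎

**Corollary 8.** *Theorem 4 holds for $\mathbb C^N$-valued $u$ with $X$ replaced by $X+\mathbb A$. In particular, if $(X+\mathbb A)u$ has degree $\le m$, and $u$ has degree $\le m-1$ over $\{\rho>0\}$, then $u$ has degree $\le m-1$ near $p$.*

*Proof.* Take $R$ from (E3) on a small geodesic disc about $p$. Then $X(R^{-1}u)=R^{-1}(X+\mathbb A)u$, and multiplication by $R^{\pm1}$ preserves each $\mathcal H_k$. Apply Theorem 4 to the components of $R^{-1}u$. For the last statement, take $k=1-m$ and apply the result to $(u,\mathbb A)$ and to its complex conjugate. ∎

## 5. Ray transforms

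### Geometry near a convex boundary point

Let $\partial M$ be strictly convex at $p$, and extend $(M,g)$ past the boundary. Near $p$ write $M=\{\rho\le0\}$ with $d\rho\ne0$. Replacing $\rho$ by $\rho+C\rho^2$, we may assume $\nabla^2\rho>0$ near $p$.

Fix a small $T>0$ and then a sufficiently small neighbourhood $V$ of $p$. Writing $\gamma_v$ for the geodesic with initial vector $v$, define the open sets
$$\Omega_\pm=\{v\in SV:\rho(\gamma_v(\pm T))>0\}.$$
The uniform convexity of $\rho\circ\gamma_v$ on $[-T,T]$ gives three facts.

* **(G1)** $\Omega_+\cup\Omega_-=SV$.
* **(G2)** If $v\in\Omega_+\cap\Omega_-$, then $\gamma_v([-T,T])\cap M$ is empty, a point, or a single chord near $p$.
* **(G3)** If $\rho(\pi v)\ge0$, then for at least one choice of sign, $\rho(\gamma_v(\pm t))>0$ for $0<t\le T$.

### Proof of Theorem 1(a)

Extend $f$ and $\mathbb A$ smoothly, preserving their degrees. For $v\in\Omega_\pm$ over $M$, solve $(X+\mathbb A)u=f$ along the corresponding half of $\gamma_v$, with value zero where that half leaves $M$. By (G2) and the hypothesis, the two definitions agree on the overlap. By (G1) and (G3), $u$ is defined over $V\cap M$ and vanishes over $\partial M$.

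**Smoothness.** By transversality, $u$ is smooth except possibly at vectors $v_0$ tangent to $\partial M$. Near such a vector choose smooth solutions of $(X+\mathbb A)u'=f$ and $(X+\mathbb A)R=0$, with $R$ invertible. Then $w=R^{-1}(u'-u)$ is constant along orbits in $SM$.

The section $\{X\rho=0\}$ is transversal to $X$, and $\rho$ restricts to it with nonzero differential. The Morse lemma with parameters gives coordinates $(\sigma,e_1,e_2)$ near $v_0$ in which the orbits are the $\sigma$-lines and $\rho=\sigma^2-e_1$.

On the boundary $\{e_1=\sigma^2\}$ we have $w=R^{-1}u'$. This is a smooth function of $(\sigma,e_2)$, and it is even in $\sigma$. By Whitney's theorem on even functions it equals $\tilde w(\sigma^2,e_2)$ with $\tilde w$ smooth. Hence $w=\tilde w(e_1,e_2)$, and $u$ is smooth.

**Boundary jet.** Use boundary normal coordinates $(x,y)$, with $y$ the distance to $\partial M$, and measure $\theta$ from $\partial_x$. Then
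$$X=\sin\theta\,\partial_y+Z,\qquad Z=\cos\theta\,\big(\alpha_1(x,y)\partial_x+\alpha_2(x,y)\partial_\theta\big),$$
so that
$$\sin\theta\,\partial_y^{j+1}u=\partial_y^j(f-Zu-\mathbb Au).$$
If $F(\theta)$ is smooth and $F\sin\theta$ has degree $\le m$, then $F_{k-1}=F_{k+1}$ for $|k|>m$, and so $F$ has degree $\le m-1$. Starting from $u|_{y=0}=0$, induction shows that every $\partial_y^ju|_{y=0}$ has degree $\le m-1$.

Let $u^\sharp$ be the sum of the modes of $u$ with $|k|\ge m$. It vanishes to infinite order at $\partial M$, so its extension by zero is smooth. Over $M$,
$$(X+\mathbb A)u^\sharp=f-(X+\mathbb A)(u-u^\sharp)$$
has degree $\le m$, and outside $M$ the left side vanishes. Corollary 8 gives $u^\sharp=0$ near $p$. ∎

### Proof of Theorem 1(b) and (c)

For each $v\in SO$, the function $\varphi$ is nondecreasing along at least one half of $\gamma_v$. That half stays in a compact subset of $O$, and strict convexity of $\varphi$ forces it to reach $\partial M$ in finite time.

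Define $u(v)$ by solving $(X+\mathbb A)u=f$ along any half of $\gamma_v$ that reaches $\partial M$ within $O$, with value zero at the exit point. If both halves do, the two values agree by hypothesis. The function $u$ is smooth over interior points, because exits are transversal. Near each boundary point it is the function constructed in (a).

Let $\Sigma$ be the closure in $O$ of the open set of points where $u$ does not have degree $\le m-1$. By (a), $\Sigma$ misses $\partial M$. If $\Sigma\ne\emptyset$, then $\varphi$ attains its maximum on $\Sigma$ at some point $p$. A critical point of $\varphi$ is a strict local minimum, and $\Sigma$ has no isolated points. Hence $d\varphi(p)\ne0$. Corollary 8 with $\rho=\varphi-\varphi(p)$ now gives $p\notin\Sigma$, a contradiction.

This proves (b). Part (c) follows from (b) and (E1). ∎

### Proof of Theorem 3

Let $d$ be the distance to $\partial M$. Choose $\delta>0$ so small that, on $\{d\le2\delta\}$, the level curves of $d$ are smooth and strictly convex and $f=0$. Put $M_0=\{d\ge\delta\}$ and $C=\{\delta\le d<2\delta\}$. Every geodesic through a point of $C$ has a half that misses $\operatorname{supp}f$, and a geodesic that leaves $M_0$ does not return.

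Choose $q\in U$ with $0<d(q)<\delta$. In polar coordinates about $q$ we have $g=dr^2+J^2d\omega^2$, and $\omega$ has a smooth real branch on the disc $M_0$. Set $\varphi=\omega+\varepsilon e^{\Lambda r}$. The vector $Y=\partial_r-\varepsilon\Lambda e^{\Lambda r}\partial_\omega$ spans $\ker d\varphi$, and
$$\nabla^2\varphi(Y,Y)=\varepsilon\Lambda e^{\Lambda r}(\Lambda+2J_r/J)+O(\varepsilon^2).$$
Take $\Lambda$ large and then $\varepsilon>0$ small. The level curves of $\varphi$ in $M_0$ are then strictly convex. Their tangent geodesics are nearly radial, so they all meet $U$.

Let $u_-(v)$ be the integral of $f$ over the backward half of $\gamma_v$, and let $u_+(v)$ be minus the integral over the forward half. The difference $u_--u_+=If$ vanishes on a neighbourhood $\mathcal O$ of $\{d\varphi(v)=0\}$. So setting $u=u_\pm$ where $\pm d\varphi(v)\ge0$ defines a smooth solution of $Xu=f$ on $SM_0$.

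Over $C$, one of $u_\pm(v)$ is zero for each $v$, so $u=0$ on the part of $\mathcal O$ over $C$. Consequently, at any point of $C$ where $u$ has finite degree, $u$ vanishes on the whole fibre.

Define $\Sigma\subset M_0$ as in the previous proof, and suppose $p$ maximizes $\varphi$ on $\Sigma$. Corollary 8 forces $p\in\partial M_0$. Let $v\notin\mathcal O$ be based near $p$, and follow its geodesic in the direction of increasing $\varphi$. Within a short time it either leaves $M_0$ or reaches $C\cap\{\varphi>\varphi(p)\}$, where $u=0$. In both cases $u(v)=0$. Thus $u=0$ near $p$, a contradiction.

Hence $u$ has degree $\le m-1$ on $M_0$ and vanishes over $C$. Extending it by zero completes the proof. ∎

## 6. Rigidity

Let $(V,g)$ and $(\tilde V,\tilde g)$ be surfaces without boundary. Call a smooth map $\Phi:SV\to S\tilde V$ a *conjugacy* if $d\Phi(X)=\tilde X$ and $\Phi(-v)=-\Phi(v)$. Call it *fibred* over an open set if $\pi\circ\Phi=\psi\circ\pi$ there for some map $\psi$. Differentiating along $X$ then gives $\Phi=d\psi$, so $\psi$ is a local isometry.

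**Proposition 9.** *Let $\rho$ be convex at $p\in V$. A conjugacy that is fibred over $\{\rho>0\}$ is fibred near $p$.*

*Proof.* Choose a unit vector field $e$ near $p$ and put $\psi=\pi\circ\Phi\circ e$. Then $\Phi=d\psi$ over $\{\rho>0\}$, and by continuity also at $p$. So $\psi$ is a local diffeomorphism at $p$. Pulling back by it, we may assume that both metrics live on one oriented neighbourhood of $p$, with
$$g=\tilde g\quad\text{and}\quad\Phi=\mathrm{id}\qquad\text{over }\{\rho\ge0\}. \tag{12}$$
If $w$ is a holomorphic first integral of $\tilde g$, then $w\circ\Phi$ is a first integral of $g$ that is holomorphic over $\{\rho>0\}$. By Theorem 4, it is holomorphic near $p$.

**The conformal class.** By Corollary 6, choose $w$ whose fibre average $a=w_0$ has $da(p)\ne0$. Let $\hat a$ be the fibre average of $w\circ\Phi$. By (3), $a$ is holomorphic for $\tilde g$ and $\hat a$ is holomorphic for $g$. They agree on $\{\rho\ge0\}$. So $a^{-1}\circ\hat a$ is a conformal diffeomorphism near $p$ that equals the identity on $\{\rho\ge0\}$. Pulling back again, we keep (12) and may assume that in a common coordinate
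$$g=e^{2\lambda}|dz|^2,\qquad\tilde g=e^{2\tilde\lambda}|dz|^2.$$

**The conformal factor.** Rescale both metrics. Let $\beta=(\nu,\zeta)$ be the pair from Corollary 6 for $\tilde g$, within a small $\delta$ of $(\mu,z-\mu^2\bar z)$ in $C^1$. Put $\hat\beta=(\hat\nu,\hat\zeta)=\beta\circ\Phi$. These are holomorphic first integrals of $g$ near $0$, with $\hat\nu$ odd and $\hat\zeta$ even. By (3), (12) and the identity theorem,
$$\hat\zeta_0=\zeta_0,\qquad e^\lambda\hat\nu_1=e^{\tilde\lambda}\nu_1\qquad\text{near }0.$$
Fix $z$ near $0$. These identities and the parities show that
$$E(\mu)=\frac{\hat\beta(z,\mu)-\beta(z,\mu)}{\mu}$$
is holomorphic in the unit disc, with
$$E(0)=\big((e^{\tilde\lambda-\lambda}-1)\,\nu_1,\ 0\big). \tag{13}$$
Since $\nu_1$ is close to $1$, we have $\operatorname{Re}[E(0)]\ge0$. Here $[\,\cdot\,]$ is again the sum of the squares of the two components.

Now let $|\mu|=1$. As $z\to0$, the point $\Phi(z,\mu)$ tends to $(0,\mu)$ uniformly in $\mu$. By transversality, its $\tilde g$-orbit passes through a nearby point $(z+i\eta\mu,\,e^{it}\mu)$, where $\eta,t$ are real and tend to zero with $z$. As $\beta$ is a first integral of $\tilde g$,
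$$\mu E(\mu)=\beta(z+i\eta\mu,\,e^{it}\mu)-\beta(z,\mu).$$
For the Euclidean pair, the derivatives of the right side in $t$ and $\eta$ at $z=t=\eta=0$ are $(i\mu,0)$ and $(0,2i\mu)$. Therefore
$$|E(\mu)-i(t,2\eta)|\le(C\delta+o(1))(|t|+|\eta|)\qquad\text{as }z\to0,$$
with an absolute constant $C$. For small $\delta$ and $z$ this gives $|\operatorname{Re}E|\le\frac12|\operatorname{Im}E|$ on the circle. The mean value property yields
$$0\le\operatorname{Re}[E(0)]=\frac1{2\pi}\int_0^{2\pi}\big(|\operatorname{Re}E|^2-|\operatorname{Im}E|^2\big)\,d\theta\le-\frac3{8\pi}\int_0^{2\pi}|\operatorname{Im}E|^2\,d\theta.$$
Hence $E=0$, and (13) gives $\lambda(z)=\tilde\lambda(z)$.

Thus $g=\tilde g$ near $p$, and $\Phi$ commutes with their common flow. Every orbit starting close to $p$ reaches $\{\rho>0\}$ within a short positive or negative time. By (12), $\Phi=\mathrm{id}$ over a neighbourhood of $p$. ∎

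### Proof of Theorem 2(a)

Near a strictly convex point, boundary distances are realized by short chords. They determine the boundary metric and, by the first variation formula, the directions of those chords at both ends. So the lens data of short chords near $p$ agree. This is all that we use below.

Identify the two surfaces near $p$ by boundary normal coordinates. By (E2), the metrics have the same jet along the boundary. They therefore have smooth extensions that coincide outside $M$.

Take $\rho,T,V,\Omega_\pm$ for $g$ as in Section 5, and define
$$\Phi=\tilde\phi_{\mp T}\circ\phi_{\pm T}\qquad\text{on }\Omega_\pm.$$
This makes sense because the two unit circle bundles coincide outside $M$. On the overlap, (G2) and equality of the lens data give $\tilde\phi_{2T}\circ\phi_{-T}=\phi_T$, so the two definitions agree.

By (G1), $\Phi$ is smooth on $SV$. It intertwines the flows and commutes with $v\mapsto-v$. By (G3), it is the identity over $\{\rho>0\}$. Proposition 9 gives $\Phi=d\psi$ near $p$, where $\psi$ is an isometry equal to the identity on $\{\rho\ge0\}$. Its restriction to $M$ is the required map. ∎

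### Proof of Theorem 2(b)

Since $M$ is non-trapping, each unit vector over its interior is uniquely of the form $\phi_t(v)$, where $v$ is a strictly inward boundary vector and $t$ lies between $0$ and the exit time of $v$. Put
$$\Phi(\phi_t(v))=\tilde\phi_t(v).$$
By strict convexity and equality of the exit times, this is a smooth map between the unit circle bundles of the interiors. It intertwines the flows. Equality of the lens data gives $\Phi(-v)=-\Phi(v)$, so $\Phi$ is a conjugacy.

Near each boundary point, the proof of (a) gives a boundary-fixing isometry $\psi$. Every geodesic through a sufficiently close point reaches the boundary, in at least one direction, inside the domain of $\psi$. Hence $\Phi=d\psi$ there, and $\Phi$ is fibred near $\partial M$.

Let $\Sigma$ be the closure of the open set of points over which $\pi\circ\Phi$ is not constant on the fibre. It is a compact subset of the interior. Take a strictly convex $\varphi$ from (E1). If $\Sigma\neq\emptyset$, let $p$ maximize $\varphi$ on $\Sigma$. As in the proof of Theorem 1(b), $d\varphi(p)\ne0$. Proposition 9 with $\rho=\varphi-\varphi(p)$ gives $p\notin\Sigma$, a contradiction.

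So $\Phi=d\psi$ for a local isometry $\psi:M\to\tilde M$ that maps interior to interior and fixes the boundary. By compactness and connectedness, $\psi$ is a covering map. Each boundary point has exactly one preimage, so $\psi$ is an isometry. ∎
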